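\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[breaklinks,colorlinks,allcolors=blue]{hyperref}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\title{\large\textbf{ON THE LEFSCHETZ DEFECT OF FANO VARIETIES\\ IN HIGHER CODIMENSION}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Z$ be an irreducible subvariety of codimension $c$ in a smooth complex Fano variety $X$. We describe the curve classes of $X$ that do not come from $Z$. For $c=1$, Casagrande showed that, with at most one exception, they are accounted for by the fibers of exceptional $\PP^1$-bundles. We prove a counterpart in every codimension, with no assumption on the singularities of $Z$, on the contractions of $X$, or on its pseudoindex. With at most $c(c+1)/2$ exceptions, the missing classes are accounted for by \textbf{semismall lines}, which behave like the exceptional lines of a codimension 2 blow-up or of a standard flip. These lines form at most $c$ connected chains. As a consequence, a Fano $n$-fold satisfies $t_X\le\rho_X\le nt_X+n(n+1)/2$, where $t_X$ is the length of its longest chain of independent semismall lines.
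\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a smooth complex Fano variety $X$ of dimension $n$ and an irreducible closed subset $Z\subseteq X$. Write $N_1(Z,X)\subseteq N_1(X)$ for the span of the classes of the curves lying in $Z$, and set
\[
\delta(Z):=\codim N_1(Z,X).
\]
The largest value of $\delta(Z)$ on prime divisors is the \emph{Lefschetz defect} $\delta_X$ of \cite{Cas12}. It never exceeds 8, and if it is at least 4 then $X$ has a del Pezzo surface as a factor \cite{Cas12}. The case $\delta_X=3$ is settled in \cite{CRS22}, while the case $\delta_X=2$ is studied in \cite{Cas14,CD15,Pas25,Cas26}. At the origin of this theory is the following fact, which says where the missing classes are.

\begin{theorem}[\cite{Cas12}, Proposition 2.5]\label{Casagrande}
Let $D$ be a prime divisor in a smooth Fano variety $X$. Then $X$ contains at least $\delta(D)-1$ pairwise disjoint smooth prime divisors $E_i$, each of them a $\PP^1$-bundle whose fiber $\ell_i$ satisfies $E_i\cdot\ell_i=-1$ and $[\ell_i]\notin N_1(D,X)$.
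\end{theorem}

Many Fano varieties with large Picard number have no divisor with large defect, but do have such subvarieties of higher codimension, for instance the loci of small contractions. In dimension 4 they have been treated by methods specific to that dimension, which lead to the theorem that a Fano 4-fold with $\rho_X>9$ is a product of surfaces \cite{Cas25}. The proof of Theorem \ref{Casagrande} runs a Mori program for $-D$, and so it does not apply in higher codimension.

A second source of information is the generalized Mukai conjecture $\rho_X(\iota_X-1)\le n$, where $\iota_X$ is the least anticanonical degree of a rational curve. It was formulated in \cite{BCDD03} and recently proved in \cite{OAI26} by means of quantum cohomology. It is empty as soon as $X$ contains a \emph{line}, that is, a rational curve of anticanonical degree 1, and this happens whenever $\rho_X>n$.

In this paper we treat subvarieties of any codimension in Fano varieties that may contain lines. We find that only one kind of line can be responsible for a large defect. We call these lines \emph{semismall} (Definition \ref{DefSemismall}). A semismall family of lines \emph{of type $e$} sweeps out a locus $E$ of codimension $e$. Its members through a general point of $E$ fill a subvariety whose normalization is $\PP^e$, and chains of them sweep out nothing of larger dimension. The models are the exceptional lines of a codimension 2 blow-up ($e=1$) and of a standard flipping contraction ($e\ge2$).

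By a \emph{chain} we mean a sequence of curves in which each one meets the next. Our main result is the following.

\begin{theorem}\label{Main}
Let $X$ be a smooth Fano variety and $Z\subset X$ an irreducible closed subset of codimension $c$. There are rational curves $C_1,\dots,C_{\delta(Z)}$, whose classes form a basis of $N_1(X)/N_1(Z,X)$, with the following properties.
\begin{itemize}
\item[(i)] $\sum_i(-K_X\cdot C_i-1)\le c$.
\item[(ii)] After discarding at most $c(c+1)/2$ of them, the remaining $C_i$ are semismall lines of type at most $c$, and they can be arranged in at most $c$ chains.
\end{itemize}
\end{theorem}

None of these bounds involves $\dim X$. When $Z$ is a point, $(i)$ gives back the inequality of \cite{OAI26}, with a proof that does not use Gromov--Witten theory. The main point is $(ii)$, which concerns the case $\iota_X=1$. For $c=1$ it produces $\delta(Z)-1$ semismall lines, the same number as in Theorem \ref{Casagrande}, although it says less about their loci.

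Let $t_X$ be the maximal length of a chain of semismall lines with linearly independent classes, with $t_X=0$ if there are no semismall lines. On a del Pezzo surface, these are chains of $(-1)$-curves.

\begin{corollary}\label{MainCor}
In the setting of Theorem \ref{Main} we have $\delta(Z)\le c\,t_X+c(c+1)/2$. In particular, every smooth Fano $n$-fold satisfies
\[
t_X\le\rho_X\le n\,t_X+\frac{n(n+1)}{2}.
\]
Thus $X$ contains a semismall line if $\rho_X>n(n+1)/2$, and it contains two intersecting semismall lines with different classes if $\rho_X>n(n+3)/2$.
\end{corollary}

One can compare the last assertion with the first step of the Mori--Mukai classification: a Fano 3-fold with $\rho_X>3$ is the blow-up of a Fano 3-fold along a curve \cite{MM81}.

We do not bound $t_X$. Hence we do not obtain a bound for $\delta(Z)$ in terms of $c$ alone, nor the expected inequality $\rho_X\le 9n/2$ (see \cite[Remark 12]{AN14}). We also do not know whether $c(c+1)/2$ can be replaced by $c$, which would be optimal.

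The proof enlarges $Z$ step by step. The key step, Proposition \ref{Enlarge}, starts from rational curves joining a general point of $X$ to $Z$. We compactify them inside a weighted projective space, as in \cite{MM07}. The idea of applying this compactification at a general point, where all curves are free, is taken from \cite{OAI26}. We use it to show that certain degenerate curves sweep out a large locus, and we then stratify that locus by the span of the components of the curves. The other step, sweeping a subvariety by lines, is a version of the classical argument with unsplit families \cite[\S5]{BCDD03}.

\paragraph{Structure of the paper.} In Section \ref{SecLines} we define semismall lines and describe their loci. In Section \ref{SecCycles} we study the rational cycles that meet a given subvariety. In Section \ref{SecProof} we prove Theorem \ref{Main} and Corollary \ref{MainCor}, and give some examples.

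\paragraph{Notation and conventions.}
All varieties are complex, and $X$ is always a smooth Fano variety of dimension $n$. The \emph{degree} of a 1-cycle, or of a morphism $\PP^1\to X$, is its degree with respect to $-K_X$. The class of a 1-cycle $C$ in $N_1(X)$ is $[C]$. The projections of $X\times X$ are $p_1,p_2$. The empty set has dimension $-\infty$. For free and very free rational curves, and for Chow varieties, we refer to \cite{Kol96}.

\section{Semismall lines}\label{SecLines}

\subsection{Setting}
A \emph{family of lines} is an irreducible component $V$ of the normalized space of rational curves on $X$ whose members have degree 1. A cycle of degree 1 is irreducible and reduced, so $V$ is proper. It carries a universal $\PP^1$-fibration $U\to V$, and $\dim V\ge n-2$ \cite[II.1.2, II.2]{Kol96}.

We write $[V]$ for the class of its members and $E_V$ for their union. For $x\in E_V$, we write $F_x$ for the union of the members through $x$. Every irreducible component of $F_x$ contains $x$.

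Let $\beta\in N_1(X)$ be nonzero. A \emph{$\beta$-correspondence} is an irreducible closed subset $R\subseteq X\times X$ such that
\[
[p_{1*}\Gamma]-[p_{2*}\Gamma]\in\RR\beta\quad\text{for every curve }\Gamma\subseteq R.
\]

\begin{lemma}\label{Corr}
\begin{itemize}
\item[(i)] Let $V$ be a family of lines and $R_V$ the image of $U\times_VU$ in $X\times X$. Then $R_V$ is a $[V]$-correspondence of dimension $\dim V+2\ge n$. Its fiber over $x\in E_V=p_1(R_V)$ is $F_x$, and $\dim F_x\ge\codim E_V$.
\item[(ii)] If $R$ and $R'$ are $\beta$-correspondences, so is every irreducible component of
\[
R\circ R':=\{(x,z)\mid (x,y)\in R\text{ and }(y,z)\in R'\text{ for some }y\}.
\]
\item[(iii)] If $\beta$ spans an extremal ray with contraction $\varphi\colon X\to Y$, every irreducible closed subset of $X\times_YX$ is a $\beta$-correspondence.
\end{itemize}
\end{lemma}
\begin{proof}
A curve in $R_V$ is the image of a curve in $U\times_VU$. The latter gives a ruled surface with two sections, and their difference is numerically a multiple of the fiber. By bend and break, only finitely many members of $V$ contain two given distinct points, so $U\times_VU\to R_V$ is generically finite. This proves $(i)$.

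For $(ii)$, lift a curve to $R\times_XR'$ and add the two relations. Statement $(iii)$ holds because $\ker\varphi_*=\RR\beta$.
\end{proof}

\begin{definition}\label{DefSemismall}
A family of lines $V$ is \emph{semismall} if every $[V]$-correspondence $R$ with $p_1(R)\supseteq E_V$ has dimension at most $n$. Its \emph{type} is $\codim E_V$, and its members are called \emph{semismall lines}.
\end{definition}

Correspondences will be used through the following lemma.

\begin{lemma}\label{Sweep}
Let $Z\subseteq X$ be irreducible and closed, and let $N\subseteq N_1(X)$ be a subspace containing $N_1(Z,X)$. Let $V$ be a family of lines with $[V]\notin N$ and $E_V\cap Z\ne\emptyset$. Then:
\begin{itemize}
\item[(i)] $\codim E_V\le\codim Z$.
\item[(ii)] Let $R$ be a $[V]$-correspondence with $p_1(R)\supseteq E_V$. Let $W$ be an irreducible component of $R\cap(Z\times X)$, and set $Z':=p_2(W)$. Then
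\[
\dim Z'\ge\dim Z+\dim R-n,\qquad N_1(Z',X)\subseteq N+\RR[V].
\]
\end{itemize}
\end{lemma}
\begin{proof}
Take $x\in E_V\cap Z$. All curves in $F_x$ have class in $\RR[V]$, so $F_x\cap Z$ is finite. Since $x$ lies on every component of $F_x$ and $X$ is smooth, we get $\dim F_x+\dim Z\le n$. Now $(i)$ follows from Lemma \ref{Corr}$(i)$.

As $X\times X$ is smooth, $\dim W\ge\dim R+\dim Z-n$. If $p_2$ contracted a curve $\Gamma\subseteq W$, then $[p_{1*}\Gamma]$ would be a nonzero element of $N\cap\RR[V]=0$. Hence $\dim Z'=\dim W$. Every curve in $Z'$ is the image of a curve $\Gamma\subseteq W$, and $[p_{2*}\Gamma]\in[p_{1*}\Gamma]+\RR[V]\subseteq N+\RR[V]$.
\end{proof}

\subsection{The locus of a semismall family}

\begin{proposition}\label{Geometry}
Let $V$ be a semismall family of type $e$, and let $x\in E_V$ be general. Then:
\begin{itemize}
\item[(i)] $\dim V=n-2$ and $1\le e\le n/2$.
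\item[(ii)] $F_x$ is irreducible of dimension $e$, and $F_y=F_x$ for general $y\in F_x$.
\item[(iii)] The normalization of $F_x$ is $\PP^e$, and $-K_X$ pulls back to $\OO_{\PP^e}(1)$.
\item[(iv)] If $[V]$ spans an extremal ray, its contraction $\varphi$ is birational, the fiber through $x$ has dimension $e$, and $\dim\varphi(E_V)=n-2e$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{Corr}$(i)$ we have $\dim R_V=n$. Hence $\dim V=n-2$, and $F_x$ has pure dimension $e$. Since $F_x$ contains a line and lies in $E_V$, we get $(i)$.

Let $G_x$ be the union of the members of $V$ that meet $F_x$. It is the fiber of $R_V\circ R_V$ over $x$, so $\dim G_x\le e$ by Lemma \ref{Corr}$(ii)$. Thus every component $F$ of $F_x$ is a component of $G_x$. If $y\in F$ lies on no other component of $G_x$, then every member of $V$ through $y$ lies in $F$. As $\dim F_y\ge e$, this gives $F_y=F$. The points $y$ obtained in this way are dense in $E_V$, so the general fiber of $R_V\to E_V$ is irreducible. This proves $(ii)$.

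For $(iii)$ we use a standard argument from adjunction theory. Let $\tilde F\to\bar F$ be a resolution of the normalization of $F_x$, and let $L$ be the pullback of $-K_X$ to $\tilde F$, which is nef and big. By $(ii)$, two general points of $\tilde F$ lie on a rational curve of $L$-degree 1. The general such curve is very free, so its degree with respect to $-K_{\tilde F}$ is at least $e+1$. It follows that $h^0(K_{\tilde F}+tL)=0$ for $1\le t\le e$. Moreover $\chi(\OO_{\tilde F})=1$, because $\tilde F$ is rationally connected. Kawamata--Viehweg vanishing and Serre duality now give
\[
\chi(K_{\tilde F}+tL)=\binom{t-1}{e}.
\]
Hence $L^e=1$, $K_{\tilde F}\cdot L^{e-1}=-(e+1)$, and $K_{\tilde F}+(e+1)L$ is linearly equivalent to an effective divisor. This divisor has zero intersection with $L^{e-1}$, so it is exceptional over $\bar F$. Therefore $\bar F$ has canonical Gorenstein singularities, and $-K_{\bar F}$ is $e+1$ times the pullback of $-K_X$. We conclude by the Kobayashi--Ochiai theorem \cite[Theorem 3.1.6]{BS95}.

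Finally, if $\varphi\colon X\to Y$ were of fiber type, $X\times_YX$ would have a component of dimension greater than $n$ dominating $X$, against Lemma \ref{Corr}$(iii)$. By the same lemma, the components of $E_V\times_YX$ that dominate $E_V$ have dimension at most $n$. So the fiber through $x$ has dimension at most $e$. It contains $F_x$, and $(iv)$ follows.
\end{proof}

\begin{example}\label{ExSemismall}
Let $\varphi\colon X\to Y$ be an elementary contraction which is semismall, that is, $\dim X\times_YX\le n$. Then every family $V$ of lines contracted by $\varphi$ is semismall.

Indeed, let $R$ be a $[V]$-correspondence. The maps $\varphi\circ p_1$ and $\varphi\circ p_2$ contract the same curves in $R$. Hence their fibers have the same connected components, and their images have the same dimension $s$. Over a general point of either image, the fiber of $\varphi$ has dimension at most $(n-s)/2$. So $\dim R\le s+(n-s)=n$.

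This applies to the blow-up of a smooth irreducible subvariety of codimension 2, and to any elementary contraction whose exceptional locus is a $\PP^e$-bundle of codimension $e$ over its image. On the other hand, by Proposition \ref{Geometry}$(iv)$, no line is semismall if $\rho_X=1$, and the lines in the singular fibers of an elementary conic bundle are not semismall.
\end{example}

\section{Rational cycles meeting a subvariety}\label{SecCycles}

\subsection{Setting}\label{SettingCycles}
Throughout this section we fix an irreducible closed subset $Z\subset X$, of dimension $m$ and codimension $c$, and a subspace $N$ with
\[
N_1(Z,X)\subseteq N\subsetneq N_1(X).
\]
A \emph{rational cycle} is a nonzero effective 1-cycle with connected support whose components are rational curves. For such a cycle $C$, let $N(C)$ be the span of $N$ and of the classes of the components of $C$. Set $\rk C:=\dim N(C)/N$. Clearly $\rk C\le\deg C$.

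For positive integers $a$ and $k$, define
\[
Y_{a,k}:=\bigcup\{\Supp C\mid C\text{ a rational cycle meeting }Z,\ \deg C=a,\ \rk C\ge k\}.
\]

Let us check that these sets are closed. The rational cycles of degree $a$ that meet $Z$ form a projective subset $\mathcal C_a$ of the Chow variety \cite[II.2.2]{Kol96}. Given a sequence of classes $\gamma=(\gamma_1,\dots,\gamma_s)$, we say that $C\in\mathcal C_a$ has \emph{type} $\gamma$ if it is a sum of nonzero effective cycles with classes $\gamma_1,\dots,\gamma_s$. Only finitely many types occur. The cycles of type $\gamma$ form a closed subset $\mathcal C_\gamma\subseteq\mathcal C_a$, because the addition of cycles is a proper map. So the union $Y_\gamma$ of their supports is closed.

Put $N(\gamma):=N+\sum_i\RR\gamma_i$. If $C$ has type $\gamma$, then $N(\gamma)\subseteq N(C)$, with equality for the type of the finest decomposition of $C$. Hence
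\begin{equation}\label{Union}
Y_{a,k}=\bigcup_{\dim N(\gamma)/N\ge k}Y_\gamma,
\end{equation}
which is closed.

\subsection{A lower bound for the dimension}
Our first goal is to show that some $Y_{a,1}$ is large. We need two standard facts on free curves.

\begin{lemma}\label{VeryFree}
There is a very free morphism $f\colon\PP^1\to X$, of degree at least $n+2$, such that $f(\infty)\in Z$ and $[f_*\PP^1]\notin N$.
\end{lemma}
\begin{proof}
By the cone theorem, rational curves span $N_1(X)$. Any rational curve is the handle of a comb with very free teeth that can be smoothed to a free curve (\cite[II.7]{Kol96}, \cite[Proposition 2.4]{TZ14}). So free curves span $N_1(X)$, and there is a free curve $C_0$ with $[C_0]\notin N$. We may deform it to pass through a general point $y$.

Fix $z\in Z$. Since $X$ is rationally connected, there is a very free curve $C_1$ through $y$ and $z$ \cite[IV.3.9]{Kol96}. If $[C_1]\notin N$, we take $C_1$. Otherwise, glue $C_0$ and $C_1$ at $y$. The pullback of $T_X$ to the resulting nodal curve, twisted down by two smooth points of $C_1$, has no $H^1$. So this curve can be smoothed, keeping $z$ fixed, to a very free curve of class $[C_0]+[C_1]\notin N$.

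In both cases we parametrize the curve so that $\infty$ maps to $z$. Composing with a power map $t\mapsto t^j$ makes the degree large.
\end{proof}

\begin{lemma}\label{Count}
Let $Y\subseteq X$ be closed and $d'\ge0$. For general $x\in X$, the morphisms $g\colon\PP^1\to X$ of degree $d'$ with $g(0)=x$ and $g(\infty)\in Y$ form a set of dimension at most $d'+\dim Y-n$.
\end{lemma}
\begin{proof}
As $x$ is general, every such $g$ has $g^*T_X$ globally generated \cite[II.3.10]{Kol96}; this is trivial when $d'=0$. The morphisms of degree $d'$ with this property form a smooth scheme of dimension $d'+n$, on which evaluation at $\infty$ is smooth. The preimage of $Y$ has therefore dimension at most $d'+\dim Y$. Now take the fiber over a general point of the evaluation at $0$.
\end{proof}

\begin{proposition}\label{Large}
There is an integer $a\ge1$ such that $\dim Y_{a,1}\ge m+a-1$.
\end{proposition}
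\begin{proof}
Suppose instead that
\begin{equation}\label{Small}
\dim Y_{a,1}\le m+a-2\quad\text{for every }a\ge1.
\end{equation}
Let $\beta\notin N$ and $d\ge n+2$ be the class and the degree of a morphism as in Lemma \ref{VeryFree}. Its deformations with the same value at $\infty$ send $0$ to a general point. So we can fix $x\in X$ such that
\[
\{f\in\Hom(\PP^1,X)\mid [f_*\PP^1]=\beta,\ f(0)=x,\ f(\infty)\in Z\}
\]
is nonempty, and such that Lemma \ref{Count} holds for all the sets $Y_{a,1}$ with $a\le d$ and all $d'\le d$. Let $H$ be an irreducible component of this set. Every component of $\Hom(\PP^1,X)$ of degree $d$ has dimension at least $d+n$, and $\{x\}\times Z$ has codimension $n+c$ in $X\times X$. Hence
\[
\dim H\ge d-c\ge2.
\]

\smallskip\noindent\emph{Step 1: a compactification.}
Embed $X$ in $\PP^r$ by $-\nu K_X$, for some $\nu>0$, with $x=[1:0:\dots:0]$. Let $\mathbb A$ be the affine space of the $(r+1)$-tuples of polynomials
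\[
F(t)=(1,0,\dots,0)+u_1t+\dots+u_{\nu d}\,t^{\nu d},\qquad u_i\in\mathbb C^{r+1}.
\]
A morphism $g\colon\PP^1\to X$ of degree at most $d$ with $g(0)=x$ is given by a unique tuple $F^g\in\mathbb A$ without common factor. Rescaling $t$ defines an action of $\mathbb C^*$ on $\mathbb A$, with weight $i$ on $u_i$. Removing the constant tuple and taking the quotient, we get a weighted projective space $\mathbb W$.

The set $H$ is invariant under rescaling and injects into $\mathbb A$. So the closure $\bar H$ of its image in $\mathbb W$ satisfies
\[
\dim\bar H\ge d-c-1\ge1.
\]

Let $\Sigma\subseteq\mathbb A$ be the set of the tuples $q^\nu F^g$, where $q$ is a polynomial with $q(0)=1$, the morphism $g\colon\PP^1\to X$ is possibly constant, $g(0)=x$, and
\[
a:=d-\deg g-\deg q\ge1,\qquad g(\infty)\in Y_{a,1}.
\]
This set is constructible and invariant. By Lemma \ref{Count} and \eqref{Small}, the part of $\Sigma$ with given degrees has dimension at most
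\[
\deg q+\deg g+(m+a-2)-n=d-c-2.
\]
Thus the closure $\bar\Sigma$ of its image in $\mathbb W$ has dimension at most $\dim\bar H-2$.

A general complete intersection curve in $\bar H$ therefore misses $\bar\Sigma$, and its general point comes from $H$. We obtain a smooth projective curve $B$ and a rational map $B\dashrightarrow H$ such that the induced morphism $h\colon B\to\mathbb W$ is nonconstant and misses $\bar\Sigma$.

\smallskip\noindent\emph{Step 2: a ruled surface.}
The coefficients $u_i$ are now tuples of rational functions on $B$. For $b\in B$ put $\lambda_b:=\min_i\ord_b(u_i)/i$, where the order of a tuple is the least order of its entries. After replacing $B$ by a finite cover, we may assume that all the $\lambda_b$ are integers. Set $M:=\OO_B(-\sum_b\lambda_b\,b)$. The entries of the $u_i$ are regular sections of the bundles $M^{\otimes i}$, they have no common zero, and they define $h$. As $h$ is nonconstant, $\deg M>0$.

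Let $P\to B$ be the $\PP^1$-bundle that compactifies the total space of $M^{-1}$. Denote its fibers by $P_b$, its zero section by $\sigma_0$ and its section at infinity by $\sigma_\infty$. Since $\sigma_0^2=-\deg M$ and $\sigma_0\cdot\sigma_\infty=0$, we have
\begin{equation}\label{Sections}
\sigma_\infty\equiv\sigma_0+(\deg M)P_b.
\end{equation}
The entries of $F$ are sections of $\OO_P(\nu d\,\sigma_\infty)$, and their restriction $F_b$ to $P_b$ represents $h(b)$. They have finitely many common zeros, none of them on $\sigma_0$. Blowing up over these base points, we get a smooth surface $\pi\colon S\to P$ and a morphism $g\colon S\to X$. This morphism contracts $\sigma_0$ to $x$, maps the strict transform $\tilde\sigma_\infty$ of $\sigma_\infty$ into $Z$, and sends the class of a fiber to $\beta$.

\smallskip\noindent\emph{Step 3: the base points.}
Fix $b\in B$, and let $g_b$ be the restriction of $g$ to the strict transform $\tilde P_b\simeq\PP^1$. Write
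\[
\pi^*P_b=\tilde P_b+\sum_pA_p,
\]
where $p$ runs over the base points on $P_b$ and $A_p$ is effective with support $\pi^{-1}(p)$. Let $G_p$ be the part over $p$ of the fixed divisor of $\pi^*F$. As $G_p\cdot\pi^*P_b=0$, we have
\[
\nu\deg g_*A_p=-G_p\cdot A_p=G_p\cdot\tilde P_b=\ord_p(F_b)>0.
\]
So $g_*A_p$ is a rational cycle with support $g(\pi^{-1}(p))$, and every common zero of $F_b$ has order divisible by $\nu$. In particular $F_b=q^\nu F^{g_b}$ for some polynomial $q$ with $q(0)=1$.

Suppose that $p=\sigma_\infty(b)$ is a base point. The cycle $g_*A_p$ has degree $a=d-\deg g_b-\deg q$. Since $\pi^{-1}(p)$ meets both $\tilde P_b$ and $\tilde\sigma_\infty$, this cycle passes through $g_b(\infty)$ and meets $Z$. If its rank were positive, we would have $g_b(\infty)\in Y_{a,1}$ and hence $h(b)\in\bar\Sigma$. This is excluded, so all its components have class in $N$.

The divisor $\pi^*\sigma_\infty$ consists of $\tilde\sigma_\infty$ and of curves lying over base points on $\sigma_\infty$. We conclude that $[g_*\pi^*\sigma_\infty]\in N$. On the other hand, \eqref{Sections} gives $[g_*\pi^*\sigma_\infty]=(\deg M)\beta\notin N$, a contradiction.
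\end{proof}

\subsection{Stratification by rank}
The set $Y_{a,1}$ may contain curves of many different classes, because its cycles can degenerate in many ways. We now show that only the degenerations occurring in codimension 1 matter.

\begin{lemma}\label{Hodge}
Let $Z'\subseteq X$ be irreducible and closed, and let $T\subset Z'$ be a closed subset of codimension at least 2. Then $N_1(Z',X)$ is spanned by the classes of the curves in $Z'$ that are disjoint from $T$.
\end{lemma}
\begin{proof}
We may assume that $s:=\dim Z'\ge2$. The span in question is a rational subspace. So it is enough to show that a Cartier divisor $D$ which has degree zero on all these curves is numerically trivial on $Z'$.

Choose $A$ such that $A$ and $A+D$ are very ample. General complete intersection curves in $Z'$ of types $A^{s-1}$ and $(A+D)\cdot A^{s-2}$ miss $T$. Hence $D\cdot A^{s-1}\cdot Z'=D^2\cdot A^{s-2}\cdot Z'=0$. By the Hodge index theorem, in the form of \cite[Theorem 9.6.3]{Kle05}, these two equalities imply $D|_{Z'}\equiv0$.
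\end{proof}

\begin{proposition}\label{Enlarge}
There are integers $1\le k\le a\le c+1$, a rational cycle $C$ of degree $a$ and rank $k$ meeting $Z$, and an irreducible closed subset $Z'\subseteq X$ such that
\[
\dim Z'\ge m+a-k,\qquad N_1(Z',X)\subseteq N(C).
\]
\end{proposition}
\begin{proof}
Take $a$ as in Proposition \ref{Large}. Then $m+a-1\le n$, that is, $a\le c+1$. Let $k\ge1$ be the largest integer with $\dim Y_{a,k}\ge m+a-k$. We have $k\le a$, because $Y_{a,k}$ is empty for $k>a$. Let $Z'$ be an irreducible component of $Y_{a,k}$ of maximal dimension. By the choice of $k$,
\[
\dim Y_{a,k+1}\le m+a-k-2\le\dim Z'-2.
\]

By \eqref{Union}, $Z'\subseteq Y_\gamma$ for some type $\gamma$ such that $N':=N(\gamma)$ satisfies $\dim N'/N\ge k$. A cycle $C\in\mathcal C_\gamma$ passing through a point outside $Y_{a,k+1}$ has rank at most $k$. Therefore
\begin{equation}\label{SameSpan}
N(C)=N'\text{ and }\rk C=k\quad\text{for every }C\in\mathcal C_\gamma\text{ with }\Supp C\not\subseteq Y_{a,k+1}.
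\end{equation}
Such cycles exist, as $Z'\not\subseteq Y_{a,k+1}$. By Lemma \ref{Hodge}, it remains to show that $[\Gamma]\in N'$ for every irreducible curve $\Gamma\subseteq Z'$ disjoint from $Y_{a,k+1}$. We argue as in \cite[IV.3.13.3]{Kol96}.

The set $\{(y,C)\in\Gamma\times\mathcal C_\gamma\mid y\in\Supp C\}$ is projective and surjects onto $\Gamma$. Choose a smooth projective curve $B$ with a morphism $b\mapsto(y(b),C_b)$ to this set, such that $y\colon B\to\Gamma$ is surjective. By \eqref{SameSpan}, the components of $C_b$ have class in $N'$ for \emph{every} $b\in B$.

The cycle $C_b$ contains a chain of rational curves from $Z$ to $y(b)$. Choose such a chain over the geometric generic point of $B$. After replacing $B$ by a finite cover, we get morphisms
\[
y_0,y_1,\dots,y_s=y\colon B\to X,\qquad y_0(B)\subseteq Z,
\]
and, for $1\le i\le s$, a smooth projective surface $S_i\to B$ with general fiber $\PP^1$ and a morphism $S_i\to X$. This morphism sends the fiber over any $b$ into $\Supp C_b$, and it restricts to $y_{i-1}$ and $y_i$ on two sections.

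The difference of two sections of $S_i$ is numerically a combination of components of fibers. Hence $[y_{i*}B]-[y_{(i-1)*}B]\in N'$ for every $i$. As $[y_{0*}B]\in N$, we get $[y_*B]\in N'$, and so $[\Gamma]\in N'$.
\end{proof}

\section{The Lefschetz defect in higher codimension}\label{SecProof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{Main}]
We construct pairs $(Z_i,N^{(i)})$, where $Z_i\subseteq X$ is irreducible and closed and $N^{(i)}\subseteq N_1(X)$ is a subspace containing $N_1(Z_i,X)$. We start from $(Z,N_1(Z,X))$, and we stop when $N^{(i)}=N_1(X)$. At each step we select rational curves whose classes form a basis of $N^{(i+1)}/N^{(i)}$.

Suppose that $N^{(i)}\ne N_1(X)$, so that $c_i:=\codim Z_i\ge1$. We call a family of lines $V$ \emph{new} if $[V]\notin N^{(i)}$ and $E_V\cap Z_i\ne\emptyset$. There are three cases.

\begin{enumerate}
\item \emph{There is a new semismall family $V$.} Its type is at most $c_i$, by Lemma \ref{Sweep}$(i)$. Put $N^{(i+1)}:=N^{(i)}+\RR[V]$, and let $Z_{i+1}$ be given by Lemma \ref{Sweep}$(ii)$ with $R=R_V$. Then $c_{i+1}\le c_i$, and every point of $Z_{i+1}$ lies on a member of $V$ that meets $Z_i$. We select one member of $V$, to be specified below.

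\item \emph{There is a new family $V$, but no new family is semismall.} Then there is a $[V]$-correspondence $R$ with $p_1(R)\supseteq E_V$ and $\dim R\ge n+1$. Put $N^{(i+1)}:=N^{(i)}+\RR[V]$, and let $Z_{i+1}$ be given by Lemma \ref{Sweep}$(ii)$. Now $c_{i+1}\le c_i-1$. We select any member of $V$.

\item \emph{There is no new family.} Apply Proposition \ref{Enlarge} to $(Z_i,N^{(i)})$, and put $Z_{i+1}:=Z'$ and $N^{(i+1)}:=N(C)$. We select $k$ components of $C$ whose classes are independent modulo $N^{(i)}$.

If $k$ were equal to $a$, every component of $C$ would be a line with class outside $N^{(i)}$. One of them meets $Z_i$, and it would belong to a new family. Hence
\[
k\le a-1\le c_i,\qquad c_{i+1}\le c_i-(a-k)\le c_i-1.
\]
\end{enumerate}

The subspace $N^{(i)}$ grows at every step. So the process ends, and the selected curves give a basis of $N_1(X)/N_1(Z,X)$.

In Cases 1 and 2 we select lines. In Case 3 the selected curves have total degree at most $a$, so they contribute at most $a-k\le c_i-c_{i+1}$ to the sum in $(i)$. Since the sequence $c_i$ is nonincreasing, this proves $(i)$.

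For $(ii)$, we discard the curves selected in Cases 2 and 3. Each of these steps selects at most $c_i$ curves and strictly decreases the codimension. So we discard at most $c+(c-1)+\dots+1$ curves. The remaining ones are semismall lines of type at most $c$.

Group the steps of Case 1 into maximal blocks of consecutive steps. Each block starts at a codimension between $1$ and $c$, and the codimension drops between two blocks. Thus there are at most $c$ blocks.

Consider a block going from $Z_i$ to $Z_{i+t}$, with families $V_1,\dots,V_t$. Choose a point $x_t\in Z_{i+t}$. For $j=t,\dots,1$ in turn, choose a member $\ell_j$ of $V_j$ joining $x_j$ to a point $x_{j-1}\in Z_{i+j-1}$. Then $\ell_1,\dots,\ell_t$ is a chain, and these are the lines that we select for the block.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
Each chain in Theorem \ref{Main}$(ii)$ has independent classes, and so has length at most $t_X$. This gives the bound on $\delta(Z)$. If $Z$ is a point, then $c=n$ and $\delta(Z)=\rho_X$. The inequality $t_X\le\rho_X$ is clear. The last assertion follows from the upper bound in the cases $t_X=0$ and $t_X\le1$.
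\end{proof}

\subsection{Examples}

\begin{example}
Let $X=(\PP^1)^n$, and let $Z$ be a fiber of a projection onto $(\PP^1)^c$. Then $\delta(Z)=c$, and $X$ contains no lines. So Theorem \ref{Main}$(i)$ is sharp, and the number $c(c+1)/2$ in $(ii)$ cannot be replaced by anything smaller than $c$. In particular $(ii)$ is sharp for $c=1$.
\end{example}

\begin{example}
Let $X$ be a Fano variety given by the Casagrande--Druel construction, with the notation of \cite[\S2.1]{Pas25}. The section $G$ of the conic bundle has $\delta(G)=2$. The two missing classes are those of the components $\hat e$ and $e$ of a singular conic. Both are semismall of type 1 by Example \ref{ExSemismall}, and they form a single chain.
\end{example}

\begin{example}
The Fano model of the blow-up of $\PP^4$ at eight general points has $\rho_X=9$, and contains planes with normal bundle $\OO(-1)^{\oplus2}$ \cite{CCF19}. Such a plane $Z$ has $c=2$ and $\delta(Z)=8$. Theorem \ref{Main} gives at least five independent semismall lines, lying in at most two chains.
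\end{example}

\end{document}
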